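\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\newcommand{\ls}{\leqslant}
\newcommand{\gr}{\geqslant}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\cE}{\mathcal E}

\begin{document}

\title{Neighborhoods on the Grassmannian and isotropic constants of
marginals without log-concavity}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $\mu$ be any isotropic probability measure on $\R^n$ with a bounded
density, let $1\ls k\ls n-2$ and let $0<\varepsilon\ls1$. We prove that within
distance $\varepsilon$ of every $E\in G_{n,k}$ lies a subspace $F$ with
$L_{\pi_F\mu}\ls CL_\mu/\varepsilon^{1-k/n}$, where $C$ is an absolute
constant. Neither the range of $k$ nor the dependence on $\varepsilon$ can be
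improved.
\end{abstract}

\section{Introduction}

Let $\mu$ be a probability measure on $\R^n$ with density $f$. Its marginal
$\pi_F\mu$ on a $k$-dimensional subspace $F\in G_{n,k}$ has density
$$\pi_Ff(x)=\int_{x+F^\perp}f,\qquad x\in F.$$
If $\mu$ is isotropic (centered, with identity covariance) then so are its
marginals, and the isotropic constants are $L_\mu=\|f\|_\infty^{1/n}$ and
$L_{\pi_F\mu}=\|\pi_Ff\|_\infty^{1/k}$. We equip $G_{n,k}$ with the Haar
probability measure $\nu_{n,k}$ and the distance
$$d(E,F)=\inf\{\|I-U\|_{\rm op}:U\in O(n),\ U(E)=F\}.$$
The letters $C,c$ stand for positive absolute constants, not necessarily the
same at each occurrence.

Paouris and Valettas \cite{PV} proved that if $\mu$ is isotropic and
\emph{log-concave} and $k\ls\sqrt n$, then every ball of radius $\varepsilon$
in $G_{n,k}$ contains a subspace $F$ with $L_{\pi_F\mu}\ls C/\varepsilon$. For
larger $k$ they obtained the bound $CL_\mu/\varepsilon^{1-k/n}$. Klartag and
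Lehec \cite{KL} have since solved the slicing problem, so in the log-concave
class all these constants are bounded and no perturbation is needed.

Outside that class a marginal of a bounded density can be unbounded, and the
perturbation is necessary. Product measures were treated by Rudelson and
Vershynin \cite{RV}. For general densities the closest result is the
following \cite[Theorem 1.1]{DPP}.

\smallskip
\noindent{\bf Theorem} (Dann, Paouris, Pivovarov) {\it Let $f$ be a bounded
probability density on $\R^n$ and let $1\ls k\ls n-1$. For all $F$ in a set of
measure at least $1-2e^{-kn}$ one has
$\pi_Ff(x)^{1/k}\ls C\|f\|_\infty^{1/n}$, except for $x$ in a set of
$\pi_F\mu$-measure at most $e^{-kn}$.}
\smallskip

This gives small-ball estimates for a perturbation of any subspace. Because of
the exceptional set, it gives no bound on $L_{\pi_F\mu}$. Our main result is
that the neighborhood theorem of \cite{PV} holds with no convexity assumption.

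\begin{theorem}\label{main}
Let $f$ be a bounded probability density on $\R^n$, let $1\ls k\ls n-2$ and let
$0<\varepsilon\ls1$. For every $E\in G_{n,k}$ there is $F\in G_{n,k}$ with
$d(E,F)<\varepsilon$ and
$\|\pi_Ff\|_\infty^{1/k}\ls C\varepsilon^{-(1-k/n)}\|f\|_\infty^{1/n}$.
In particular, if $\mu=f\,dx$ is isotropic, then
$$L_{\pi_F\mu}\ls\frac{CL_\mu}{\varepsilon^{1-k/n}}.$$
\end{theorem}

The bound is attained, up to the value of $C$, for all $n,k,\varepsilon$. For
$k=n-1$ the statement fails in every dimension. We deduce Theorem \ref{main}
from an estimate for typical marginals. Let $\omega_j$ be the volume of the
unit ball of $\R^j$ and put $B_{n,k}=\omega_{n-k}/\omega_n^{1-k/n}$.

\begin{theorem}\label{typical}
Let $f$ be a bounded probability density on $\R^n$ and let $1\ls k\ls n-2$.
Then
\begin{equation}\label{moment}
\Big(\int_{G_{n,k}}\|\pi_Ff\|_\infty^{k+1}\,d\nu_{n,k}(F)\Big)^{\frac1{k+1}}
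\ls Ck^C\,B_{n,k}\,\|f\|_\infty^{k/n},
\end{equation}
and for all $t\gr1$,
\begin{equation}\label{tail}
\nu_{n,k}\big\{F:\|\pi_Ff\|_\infty^{1/k}>Ct\|f\|_\infty^{1/n}\big\}\ls t^{-kn/4}.
\end{equation}
\end{theorem}

With $t=e^4$, \eqref{tail} removes the exceptional set of points from the
theorem of \cite{DPP} in every dimension $k$ where this is possible. The
uniform density on the Euclidean ball of volume one has
$\|\pi_Ff\|_\infty=B_{n,k}$ for all $F$. Hence, after taking $k$-th roots, the
constant in \eqref{moment} is optimal up to a factor $1+O(\log(2k)/k)$,
uniformly in $n$. The exponent in \eqref{tail} is a quarter of the one proved
in \cite{PV} for log-concave measures. This costs nothing in Theorem
\ref{main}, where the power of $\varepsilon$ comes from a linear change of
variables.

Even in a fixed dimension, boundedness of typical marginals is a problem of
Kakeya type. See Falconer \cite{Fa} and Drury \cite{Dru} for $k<n/2$, and
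Bourgain \cite{Bo} and R.~Oberlin \cite{Ob} for compactly supported densities
and $n-k\gr C\log n$. We follow Bourgain's scheme, which combines a Kakeya
maximal estimate with the $L^2$ smoothing of the X-ray transform. Hong, Liang
and Shen \cite{HLS} recently applied this scheme to bounded compactly supported
functions, assuming the Kakeya maximal conjecture. They also report that a
preprint of OpenAI on local smoothing gives that conjecture in all dimensions.
The constants in \cite{Fa,Dru,Bo,Ob,HLS} depend on the dimension in an
unspecified way, whereas Theorem \ref{main} is a statement about this
dependence. We therefore prove in full a Kakeya estimate whose constant is
polynomial in the dimension (Proposition \ref{kakeya}). The proof rests on the
superharmonicity of a quaternionic Monge--Amp\`ere energy with respect to a
parameter.

Section 2 collects background material and Section 3 contains the Kakeya
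estimate. The two theorems are proved in Section 4, and optimality is discussed
in Section 5.

\section{Grassmann manifold and quaternionic forms}

\noindent{\bf \S2.1. The Grassmann manifold.} We write $\E$ for the integral
with respect to Haar measure. We shall use that
$\|P_E-P_F\|_{\rm op}\ls d(E,F)\ls\sqrt2\|P_E-P_F\|_{\rm op}$, and the following
consequence of Szarek's entropy bound (\cite{Sz}; see
\cite[Corollary 2.2]{PV}):
\begin{equation}\label{szarek}
\nu_{n,k}\{F:d(E,F)<1/2\}\gr c^{kn}.
\end{equation}
Since $j\mapsto\log\omega_j$ is concave, $B_{n,k}^{1/k}$ decreases in $k$, and
$1\ls B_{n,k}^{1/k}\ls B_{n,1}\ls C$.

We also need the inequality of Drury and Christ \cite{Dru,Ch}, with the sharp
constant found by Drouot \cite[Theorem 1.1]{Dro}. If $1\ls m<n$, $l=n-m$ and
$s_j=|S^j|/2$, then
\begin{equation}\label{DC}
\int_{G_{n,m}}\|\pi_Hf\|_{n+1}^{n+1}\,d\nu_{n,m}(H)\ls
\frac{s_l^n}{s_n^l}\,\|f\|_{\frac{n+1}{l+1}}^{n+1}.
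\end{equation}
For $l=1$ the constant is at most $(C\sqrt n)^{n+1}$. The ratio $s_j/\omega_j$
increases with $j$ and lies in $[1,C\sqrt j]$, so
$s_l/s_n^{l/n}\ls(C\sqrt n)^{m/n}B_{n,m}$. Also $n^{m/n}\ls2m$. Thus every
probability density $f\ls1$ satisfies
\begin{equation}\label{DC2}
\int_{G_{n,m}}\|\pi_Hf\|_{n+1}^{n+1}\,d\nu_{n,m}(H)\ls(C\sqrt m\,B_{n,m})^n,
\qquad 1\ls m\ls n,
\end{equation}
the case $m=n$ being trivial.

\medskip
\noindent{\bf \S2.2. Quaternionic forms.} We use Alesker's quaternionic
Monge--Amp\`ere operator \cite{Al1} in the formalism of Wan and Wang
\cite{WW,Wa}. Only the following elementary facts are needed.

Let $\Lambda$ be the exterior algebra of $\mathbb C^{2m}$, with orthonormal
generators $e_j,e_j'$, $1\ls j\ls m$. Let $J$ be the antilinear algebra
automorphism with $Je_j=e_j'$ and $Je_j'=-e_j$. Put $\beta=\sum e_j\wedge e_j'$,
and identify forms of top degree with numbers by setting $\beta^m=1$. A
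$2$-form $\Omega$ is \emph{real} if $J\Omega=\Omega$. Real forms correspond
bijectively to Hermitian operators $T$ commuting with $J$, by
$\Omega=\frac12\sum_bTb\wedge Jb$, where $b$ runs over any orthonormal basis.
We order them as operators. By the spectral theorem
$\Omega=\sum_{j=1}^m\lambda_j\eta_j\wedge J\eta_j$ in some orthonormal basis
$(\eta_j,J\eta_j)$. We call the $\lambda_j$ the eigenvalues of $\Omega$. Then
$\Omega^m=\prod\lambda_j$, which equals $(\det T)^{1/2}$ when $\Omega\gr0$.
Consequently:
\begin{itemize}
\item $\log\Omega^m$ is concave and increasing on $\{\Omega>0\}$, and
$(\Omega+\Omega')^m\gr\Omega^m+\Omega'^m$ for $\Omega,\Omega'\gr0$.
\item For a $1$-form $\eta$, the form $\eta\wedge J\eta$ has eigenvalues
$|\eta|^2,0,\dots,0$. Moreover $\eta\wedge J\eta\wedge\Omega^{m-1}>0$ if
$\eta\ne0$ and $\Omega>0$, and
$\pm(\eta\wedge J\zeta+\zeta\wedge J\eta)\ls2|\eta||\zeta|\beta$.
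\end{itemize}

Write $X=(\theta,w,a)\in(\R^m)^3$. On $\Lambda$-valued functions of $X$ let
$\partial_0=\sum e_j\wedge\partial_{a_j}$ and
$\partial_1=\sum e_j'\wedge\partial_{a_j}$. For
$q=(\sigma,\tau)\in\mathbb C^2$ with $\tau\neq0$ let
\begin{align*}
d_0&=\sum e_j\wedge(\partial_{\theta_j}+i\partial_{w_j})-\sigma\partial_0+\tau\partial_1,\\
d_1&=\sum e_j'\wedge(\partial_{\theta_j}-i\partial_{w_j})-\bar\sigma\partial_1-\bar\tau\partial_0,
\qquad\qquad\Delta_q=d_0d_1.
\end{align*}
The operators $\partial_0,\partial_1,d_0,d_1$ are odd derivations with constant
coefficients. They anticommute, have square zero and can be integrated by
parts. We have $Jd_0=d_1J$ and $Jd_1=-d_0J$. If $u$ is a real function and
$D^2u=\sum c_l\,\xi_l\otimes\xi_l$ at a point, then
$\Delta_qu=\sum c_l\,\eta_l\wedge J\eta_l$ there, with
$\eta_l=d_0\langle\cdot,\xi_l\rangle$. Here $\eta_l\ne0$ when $\xi_l\ne0$. So
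$\Delta_qu$ is real and increases with $D^2u$, and
$v\mapsto\Delta_qv\wedge\Omega^{m-1}$ is elliptic if $\Omega>0$.

For $q=(0,1)$ we write $\Delta=\Delta_q$. In this case $|d_0u|=|\nabla u|$ for
real $u$, and $\Delta|\theta|^2=\Delta|w|^2=\Delta|a|^2=2\beta$. Hence
$\pm\Delta u\ls3\|D^2u\|_{\rm op}\,\beta$, and
\begin{equation}\label{rules}
\begin{gathered}
\Delta\psi(u)=\psi'(u)\Delta u+\psi''(u)\,d_0u\wedge Jd_0u,\\
\pm\big(\Delta(uv)-u\Delta v-v\Delta u\big)\ls2|\nabla u||\nabla v|\beta.
\end{gathered}
\end{equation}
In particular $\Gamma=-(1+|X|^2)^{-1/2}$ satisfies
$\Delta\Gamma\gr3(1+|X|^2)^{-5/2}\beta$.

A general $q$ reduces to this case. Let $\sigma=t+is$, $\tau=he^{i\alpha}$ with
$h>0$, and $u(X)=\varphi(h\theta,hw,a+t\theta+sw)$. By the chain rule,
$\Delta_qu$ is the image of $h^2\Delta\varphi$ under the automorphism
$e_j\mapsto e^{-i\alpha/2}e_j$, $e_j'\mapsto e^{i\alpha/2}e_j'$, which preserves
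eigenvalues. The change of variables has Jacobian $h^{2m}$, so
\begin{equation}\label{change}
\int u\,(\Delta_qu)^m=\int\varphi\,(\Delta\varphi)^m.
\end{equation}

A smooth function $\varphi\ls0$ on $\R^{3m}$ will be called
\emph{$q$-admissible} if $\Delta_q\varphi\gr0$ and
$|D^j\varphi|=O((1+|X|)^{-1-j})$ for $j=0,1,2$. For $q=(0,1)$ we simply say
\emph{admissible}.

\section{A Kakeya estimate with polynomial constant}

\noindent{\bf \S3.1. The energy is superharmonic.} In this paragraph all
functions live on a flat torus $\R^{3m}/(L\mathbb Z)^{3m}$. Fix
$\kappa,\lambda>0$ and a smooth function $g>0$. For smooth real $u$ put
$\Omega=\kappa\beta+\Delta_qu$ and
$$M(q,u)=\int_0^1\!\!\int u\,(\kappa\beta+r\Delta_qu)^m\,dX\,dr,\qquad
\Phi(q,u)=M(q,u)-\frac1\lambda\int(e^{\lambda u}-1)g.$$
This is the usual functional of the variational approach to Monge--Amp\`ere
equations \cite{BBGZ,Wan}. For $1$-forms set
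$[\eta,\zeta]=\int\eta\wedge\zeta\wedge\Omega^{m-1}$. When $\Omega>0$, the
expression $[\eta,J\zeta]$ is a Hermitian inner product. Since
$d_0\Omega=d_1\Omega=0$, integration by parts gives
$[d_0v,d_0v']=[d_1v,d_1v']=0$, and the variations of $M$ in $u$ are
\begin{equation}\label{var}
M_u(v)=\int v\,\Omega^m,\qquad M_{uu}(v,v')=-m[d_0v,d_1v']=-m[d_0v',d_1v].
\end{equation}
We extend variations complex-linearly. By \eqref{var}, $M$ and $\Phi$ are
concave on the convex set $\{u:\Omega\gr0\}$. As $M(q,0)=0$, on this set
\begin{equation}\label{Mbounds}
\int u\,\Omega^m\ls M(q,u)\ls\kappa^m\int u.
\end{equation}

\begin{lemma}\label{exist}
For $\tau\ne0$ the equation $\Omega^m=e^{\lambda u}g$ has a unique smooth
solution $u=u^q$ with $\Omega>0$. It depends smoothly on $q$.
\end{lemma}

\begin{proof}
This is the classical continuity method (compare \cite{Al2}). Consider
$\log\Omega^m=\lambda u+\psi$, with $\psi$ on the segment from $m\log\kappa$,
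where $u=0$ is a solution, to $\log g$. The linearization is $\mathcal L-\lambda$,
where $\mathcal Lv=m\Delta_qv\wedge\Omega^{m-1}/\Omega^m$ is elliptic with no
lower order terms. It is therefore invertible between H\"older spaces. The
maximum principle gives uniqueness and a bound for $|u|$.

Differentiate the equation twice in a unit direction $\xi$. By concavity,
$\mathcal Lu_{\xi\xi}\gr\lambda u_{\xi\xi}+\psi_{\xi\xi}$, so
$u_{\xi\xi}\ls\|D^2\psi\|_\infty/\lambda$. On the other hand
$\Delta_qu\wedge\beta^{m-1}>-\kappa$, and the left-hand side is an elliptic
operator with constant coefficients. Thus $D^2u$ is bounded. Now $\Omega$ is
bounded above and $\Omega^m$ is bounded below, so the equation is uniformly
elliptic as well as concave. The Evans--Krylov and Schauder estimates
\cite[Chapters 6 and 17]{GT} bound all derivatives of $u$, and existence
follows. The implicit function theorem gives smoothness in $q$.
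\end{proof}

By concavity $u^q$ maximizes $\Phi(q,\cdot)$ on $\{\Omega\gr0\}$. Define
$$\cE(q)=\Phi(q,u^q)\gr\Phi(q,0)=0.$$
The next lemma is the key step. It is in the spirit of Berndtsson's theorems
on families of complex manifolds \cite{Be}.

\begin{lemma}\label{super}
The function $\cE$ is superharmonic on $\{\tau\ne0\}\subset\R^4$.
\end{lemma}

\begin{proof}
Let $\Box=\partial_\sigma\partial_{\bar\sigma}+\partial_\tau\partial_{\bar\tau}$.
First fix a real function $u$ and put $\alpha_0=\partial_0u$,
$\alpha_1=\partial_1u=J\alpha_0$. We omit wedge signs; terms with the factor
$m-1$ are absent if $m=1$. From the definitions,
\begin{equation}\label{dOmega}
\partial_\sigma\Omega=d_1\alpha_0,\quad
\partial_{\bar\sigma}\Omega=-d_0\alpha_1,\quad
\partial_\tau\Omega=-d_1\alpha_1,\quad
\partial_{\bar\tau}\Omega=-d_0\alpha_0,
\end{equation}
and $\Box\Omega=2\partial_0\partial_1u$. With
$\Xi=d_1\alpha_0\,d_0\alpha_1-d_0\alpha_0\,d_1\alpha_1$ this gives
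$$\tfrac1m\Box(\Omega^m)=2\,\partial_0\partial_1u\,\Omega^{m-1}-(m-1)\,\Xi\,\Omega^{m-2}.$$
We claim that, for fixed $u$,
\begin{equation}\label{boxM}
\Box M(q,u)=-m[\alpha_0,\alpha_1].
\end{equation}
The variation of $[\alpha_0,\alpha_1]$ in $u$, in a direction $v$, is the sum of
three terms. Using $\partial_i\Omega=\Delta_q\alpha_i$ and integrating by parts,
we find that they are
\begin{align*}
\int\partial_0v\,\alpha_1\Omega^{m-1}&=\int v\big(-\partial_0\partial_1u\,\Omega^{m-1}
 +(m-1)\,\alpha_1\,\Delta_q\alpha_0\,\Omega^{m-2}\big),\\
\int\alpha_0\,\partial_1v\,\Omega^{m-1}&=\int v\big(-\partial_0\partial_1u\,\Omega^{m-1}
 -(m-1)\,\alpha_0\,\Delta_q\alpha_1\,\Omega^{m-2}\big),\\
(m-1)\int\alpha_0\alpha_1\,\Delta_qv\,\Omega^{m-2}
 &=(m-1)\int v\,\Delta_q(\alpha_0\alpha_1)\,\Omega^{m-2}.
\end{align*}
By the Leibniz rule
$\Delta_q(\alpha_0\alpha_1)=-\alpha_1\Delta_q\alpha_0+\Xi+\alpha_0\Delta_q\alpha_1$.
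So the third derivatives cancel, and the sum equals
$-\frac1m\int v\,\Box(\Omega^m)$. By \eqref{var} the two sides of \eqref{boxM}
have the same variation in $u$. Both vanish at $u=0$, which proves the claim.

Now let $u=u^q$, and let subscripts on $u$ denote derivatives in the parameter.
Since $\Phi_u(q,u^q)=0$ for all $q$,
$$\Box\cE=-m[\alpha_0,J\alpha_0]+B,\qquad
B=\Phi_{\sigma u}(u_{\bar\sigma})+\Phi_{\bar\tau u}(u_\tau).$$
Put $\eta=d_0u_\sigma+d_1u_{\bar\tau}$, so that
$J\eta=d_1u_{\bar\sigma}-d_0u_\tau$. By \eqref{var} and \eqref{dOmega},
$\Phi_{\sigma u}(v)=m[\alpha_0,d_1v]$ and
$\Phi_{\bar\tau u}(v)=-m[\alpha_0,d_0v]$. Hence $B=m[\alpha_0,J\eta]$. On the
other hand, differentiating $\Phi_u(q,u^q)=0$ in $\sigma$ and $\bar\tau$ gives
\begin{align*}
B&=-\Phi_{uu}(u_\sigma,u_{\bar\sigma})-\Phi_{uu}(u_{\bar\tau},u_\tau)\\
&\gr m[d_0u_\sigma,d_1u_{\bar\sigma}]+m[d_0u_\tau,d_1u_{\bar\tau}]=m[\eta,J\eta].
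\end{align*}
By Cauchy--Schwarz,
$B^2\ls m^2[\alpha_0,J\alpha_0][\eta,J\eta]\ls m[\alpha_0,J\alpha_0]\,B$.
Therefore $\Box\cE\ls0$.
\end{proof}

\noindent{\bf \S3.2. An energy inequality.} We shall bound $\cE$ from below near
the plane $\tau=0$ and from above at $(0,1)$. Put $C_0=e^{4\pi}$, and write
points of $\R^{3m}$ also as $(z,x)\in\R^{2m}\times\R^m$.

\begin{lemma}\label{test}
Let $f\gr0$ be smooth and compactly supported on $\R^m$, and let $0<h<1/2$.
There is an admissible $\varphi$ such that
$\varphi(z,x)\ls f(x)\log(|z|^2+h^2)+A$ for $|z|\ls1$, and
$$\int(-\varphi)(\Delta\varphi)^m\ls2C_0\log(1/h)\int f^{m+1}+A.$$
The constant $A$ depends only on $m$ and on bounds for the support and the
$C^2$ norm of $f$.
\end{lemma}

\begin{proof}
All constants $A,K,K'$ below have the stated dependence. Let $S=|z|^2+h^2$. By
\eqref{rules}, $\Delta\log S$ has the eigenvalue $4/S$ with multiplicity $m-1$
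and the eigenvalue $4h^2/S^2$ once. Also
$\frac14S^{-3/4}\beta\ls\Delta S^{1/4}\ls S^{-3/4}\beta$. Take a smooth compactly
supported $0\ls\chi\ls1$ which equals $1$ near
$\{|z|\ls1\}\times{\rm supp}f$. On ${\rm supp}\,\chi$ we have
$\pm(\Delta(f\log S)-f\Delta\log S)\ls AS^{-1/2}\beta$. So for large $K$ the
function $p=f\log S+KS^{1/4}$ satisfies there
$$S^{-3/4}\beta\ls\Delta p\ls f\Delta\log S+AS^{-3/4}\beta.$$
On ${\rm supp}\,\nabla\chi$ either $|z|\gr1$ or $x\notin{\rm supp}f$, so that
$|p|\ls A$ and $|\nabla p|\ls AS^{-1/4}$. Hence, on ${\rm supp}\,\chi$,
$$\Delta(\chi^2p)\gr(\chi^2S^{-3/4}-A\chi S^{-1/4}-A)\beta,$$
and this is bounded below independently of $h$. Thus
$\varphi=\chi^2p+K'\Gamma$ is admissible for large $K'$, and it satisfies the
pointwise bound.

On ${\rm supp}\,\chi$ we have
$\Delta\varphi\ls f\Delta\log S+AS^{-3/4}\beta$. Multiplying eigenvalues,
$$(\Delta\varphi)^m\ls(4f)^mh^2S^{-m-1}+AS^{-m+1/4}.$$
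For the first term use $-\varphi\ls2f\log(1/h)+A$ and
$4^m\int h^2S^{-m-1}dz=4^m\omega_{2m}\ls C_0$. For the second use
$-\varphi\ls A(1+|\log S|)$, which gives a contribution bounded independently
of $h$. Outside ${\rm supp}\,\chi$ we have $\varphi=K'\Gamma$, and the
contribution is again bounded.
\end{proof}

\begin{proposition}\label{energy}
Let $\rho\gr0$ be smooth and compactly supported on $\R^{3m}$, and let $v$ be
admissible with $(\Delta v)^m\gr\rho$. Let
$f\in L^{m+1}(\mathbb C\times\R^m)$ be non-negative and compactly supported. For
$\sigma=t+is$ put
$$j(\sigma)=\int f(\sigma,a+t\theta+sw)\rho(X)\,dX-C_0\int f(\sigma,x)^{m+1}dx.$$
Then
$$\frac1\pi\int_{\mathbb C}\frac{j(\sigma)}{1+|\sigma|^2}\,dt\,ds\ls\int(-v)\rho.$$
\end{proposition}

\begin{proof}
The images of $\rho$ under the maps $X\mapsto a+t\theta+sw$ have uniformly
bounded densities. So by approximation we may assume that $f$ is smooth. For
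large $R$ let $\cE_R$ be the energy of \S3.1 with
$$L=5R,\qquad\kappa=R^{-3+\frac1{2m}},\qquad\lambda=R^{-\frac1{4m}},\qquad
g=\rho+\kappa^m.$$
Fix a cutoff $0\ls\chi\ls1$ which equals $1$ for $|X|\ls1$ and $0$ for
$|X|\gr2$. If $\varphi$ is $q$-admissible, regard
$\varphi^R=\chi(X/R)\varphi$ as a function on the torus. Then
$\Delta_q\varphi^R\gr-O(R^{-3})\beta$, and hence
\begin{equation}\label{cut}
\kappa\beta+\Delta_q\varphi^R\gr\big(1-O(R^{-\frac1{2m}})\big)\kappa\beta.
\end{equation}

\emph{Upper bound.} Let $u=u^{(0,1)}$. On ${\rm supp}\,\rho$ we have $v^R=v$ and
$(\kappa\beta+\Delta v)^m\gr g$. Together with \eqref{cut} this gives
$(\kappa\beta+\Delta v^R)^m\gr e^{-\lambda c_R}g$ everywhere, with
$0\ls c_R\to0$. At a minimum point of $u-v^R$ we have $\Delta u\gr\Delta v^R$, so
$u\gr-c_R$ there. As $v^R\ls0$, it follows that $u\gr v^R-c_R$ everywhere. By
\eqref{Mbounds} and $e^x-1\gr x$,
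\begin{equation}\label{upper}
\cE_R(0,1)\ls\int(-u)\rho\ls\int(c_R-v)\rho.
\end{equation}

\emph{Lower bound.} Let $\varphi$ be $q$-admissible. By \eqref{cut},
\eqref{Mbounds} and $\varphi\ls0$, for large $R$
$$\cE_R(q)\gr\Phi(q,\varphi^R)\gr\int\varphi^R(\kappa\beta+\Delta_q\varphi^R)^m
+\frac1\lambda\int(1-e^{\lambda\varphi})\rho.$$
Expand the power. For $1\ls l\ls m$ the term containing $\kappa^l$ is
$O(\kappa^lR^{3l-1})=O(R^{-1/2})$. The remaining integrand is
$O((1+|X|)^{-3m-1})$. So the right-hand side tends to
$\int\varphi(\Delta_q\varphi)^m-\int\varphi\rho$. The convergence is uniform if
$q$ stays in a compact set and the admissibility bounds are uniform.

Fix a small $h>0$ and let $|\tau|=h$. Apply the above to the function given by
Lemma \ref{test} for $f(\sigma,\cdot)$, composed with
$X\mapsto(z,x)=(h\theta,hw,a+t\theta+sw)$. On ${\rm supp}\,\rho$ we have
$|z|=O(h)$. By \eqref{change} we obtain, for $R\gr R(h)$,
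\begin{equation}\label{lower}
\cE_R(\sigma,\tau)\gr2j(\sigma)\log(1/h)-A\qquad(\sigma\in\mathbb C,\ |\tau|=h),
\end{equation}
with $A$ independent of $h$ and $R$. Only a compact set of $\sigma$ has to be
considered here, since otherwise $j=0$ and $\cE_R\gr0$.

\emph{Comparison.} The function $j$ is smooth with compact support. Therefore
$$U(\sigma,\tau)=\frac1\pi\int_{\mathbb C}
\frac{j(\sigma')}{|\sigma-\sigma'|^2+|\tau|^2}\,dt'\,ds'$$
is harmonic for $\tau\ne0$, tends to $0$ at infinity, and equals
$2j(\sigma)\log(1/|\tau|)+O(1)$ as $\tau\to0$, uniformly in $\sigma$. Let $H>1$.
After enlarging $A$, the function
$$\cE_R-U+\sup_{|\tau|=H}|U|+A\,\frac{\log(H/|\tau|)}{\log(H/h)}$$
is non-negative on the boundary of $\{h<|\tau|<H\}$, by \eqref{lower}. It has
non-negative lower limit at infinity in this region, and it is superharmonic
there by Lemma \ref{super}. So it is non-negative at $(0,1)$. Now use
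\eqref{upper}, and let $R\to\infty$, then $h\to0$, then $H\to\infty$. We get
$U(0,1)\ls\int(-v)\rho$.
\end{proof}

Note that all constants depending on $m$ have disappeared in the limit.

\medskip
\noindent{\bf \S3.3. Tubes.} We apply Proposition \ref{energy} to a density
concentrated near a graph $a=b(\theta)$, $w=0$. Derivatives are measured in
operator norm.

\begin{lemma}\label{sub}
There is an absolute constant $r_0>0$ with the following property. Let
$0<r\ls r_0$, and let $b:\R^m\to\R^m$ be smooth with $b,Db,D^2b$ bounded by
$\sqrt r$. Then there is an admissible $v$ with $|v|\ls C\log(1/r)$ and
$$\Delta v\gr r^{-2}\beta\quad\text{on}\quad
\{|\theta|\ls1,\ |a-b(\theta)|^2+|w|^2\ls r^2\}.$$
\end{lemma}

\begin{proof}
Let $S=|a-b(\theta)|^2+|w|^2+r^2$, $\alpha=1/\log(1/r)$ and
$p=(S^\alpha-1)/\alpha$. For $|X|\ls4$ we have $\Delta S\gr(4-C\sqrt r)\beta$ and
$|\nabla S|^2\ls4(1+r)(S-r^2)$. By \eqref{rules}, if $r_0$ is small,
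$$\Delta p\gr S^{\alpha-1}\big(4\alpha-C\sqrt r+4(1-\alpha)r^2/S\big)\beta
\gr S^{\alpha-1}(\alpha+2r^2/S)\beta.$$
Let $0\ls\chi\ls1$ be radial, equal to $1$ for $|X|\ls3$ and to $0$ for
$|X|\gr4$, with first and second derivatives bounded by $C$. On its support
$S\ls C$, $|p|\ls C/\alpha$ and $|\nabla p|\ls3S^{\alpha-1/2}$. Hence
$$\Delta(\chi^2p)\gr\big(\alpha\chi^2S^{\alpha-1}-C\chi S^{\alpha-1/2}-C/\alpha\big)\beta
\gr-(C'/\alpha)\beta.$$
So $v=2e^2(\chi^2p+K\Gamma/\alpha)$ is admissible for a large absolute constant
$K$. On the stated set $\chi=1$ and $r^2\ls S\ls2r^2$. There
$\Delta p\gr\frac12r^{2\alpha-2}\beta=(2e^2r^2)^{-1}\beta$.
\end{proof}

\begin{proposition}\label{kakeya}
Let $n\gr2$ and $0<\delta\ls R/2$. Let $u,g\gr0$ be continuous functions on
$\R^n$ with $u(x)\ls g(x')$ whenever $|x-x'|\ls\delta$. For $F\in G_{n,n-1}$ let
$\mathcal M(F)$ be the supremum of $\int_Iu$ over the segments $I\perp F$ of
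length $R$. Then for all $\lambda>0$,
$$\nu_{n,n-1}\{\mathcal M>\lambda\}\ls\big(Cn^C\log(R/\delta)\,\|g\|_n/\lambda\big)^n.$$
\end{proposition}

\begin{proof}
By scaling assume $R=1$, and put $m=n-1$. Let $\Theta$ be the set of
$\theta\in\R^m$, $|\theta|<1/2$, such that
$\int_{-1}^1u(t,a+t\theta)\,dt>\lambda/2$ for some $|a|\ls2$. We first show that
\begin{equation}\label{local}
|\Theta|\ls\big(Cn^C\log(1/\delta)/\lambda\big)^n\int_{|y|\ls4}g(y)^n\,dy.
\end{equation}
Partition $\R^m$ into cubes of diameter $\delta/4$. In each cube $Q$ meeting
$\Theta$ choose $\theta_Q\in\Theta$ and a corresponding $a_Q$, and let $Q'$ be
the concentric cube of half the size. Choose a smooth $0\ls p\ls1$ supported in
$\bigcup Q'$ with $\int p\gr4^{-m}|\Theta|$. Using products of one-dimensional
cutoffs, choose a smooth map $b_0$ which equals $a_Q$ on $Q'$, such that
$b_0,Db_0,D^2b_0$ are bounded by $B=(Cm/\delta)^C$. Put
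$$\eta=\delta/(4B^2),\qquad r=\eta\delta/4,\qquad b=\eta b_0.$$
Then $\eta B=\sqrt r$, and $r\ls r_0$ if the constant in $B$ is large. Let $\psi$
be a smooth probability density supported in the centered ball of radius $r$ in
$\R^{2m}$, with $\psi\ls2/(\omega_{2m}r^{2m})\ls(Cm/r^2)^m$. Let
$\rho(X)=p(\theta)\psi(a-b(\theta),w)$. Multiplying the function of Lemma
\ref{sub} by $Cm$, we obtain an admissible $v$ with
$$(\Delta v)^m\gr\rho,\qquad\pi\int(-v)\rho\ls\ell\int p,\qquad
\ell:=Cm\log(1/r)\gr1.$$

Define $f(t+is,x)=\frac{6\ell}{\eta\lambda}\,g(t/\eta,x/\eta)$ for $|t|\ls\eta$,
$|s|\ls1$, $|x|\ls3\eta$, and $f=0$ elsewhere. Suppose that
$X\in{\rm supp}\,\rho$ with $\theta\in Q'$, and that $|t|\ls\eta$, $|s|\ls1$. Then
$(a+t\theta+sw)/\eta$ is within $3\delta/4$ of $a_Q+(t/\eta)\theta_Q$. Also
$1+|\sigma|^2\ls3$. Hence
$$\int\frac{f(\sigma,a+t\theta+sw)}{1+|\sigma|^2}\,dt\,ds\gr
\frac13\cdot\frac{6\ell}{\eta\lambda}\cdot2\eta\cdot\frac\lambda2=2\ell.$$
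Proposition \ref{energy} now gives
$$2\ell\int p-2C_0(6\ell/\lambda)^n\int_{|y|\ls4}g^n\ls\ell\int p.$$
Since $\ell\ls Cn^C\log(1/\delta)$, this proves \eqref{local}.

Apply \eqref{local} to $u(z+U\cdot)$ and $g(z+U\cdot)$, where $z\in\R^n$ and
$U\in O(n)$, and call the resulting set $\Theta(z,U)$. Suppose that
$|\theta|<1/2$, and that a unit segment $I$ parallel to $U(1,\theta)$ has
$\int_Iu>\lambda$. Then $\theta\in\Theta(z,U)$ for all $z$ within $1/2$ of the
midpoint of $I$. Integrating in $z$, we get
$$\big|\{|\theta|<1/2:\mathcal M((U(1,\theta))^\perp)>\lambda\}\big|\ls
8^n\big(Cn^C\log(1/\delta)\|g\|_n/\lambda\big)^n.$$
The average of the left-hand side over $U$ is
$2^{-m}\omega_m\,\nu_{n,n-1}\{\mathcal M>\lambda\}$. Finally,
$2^{-m}\omega_m\gr(C\sqrt n)^{-n}$.
\end{proof}

\section{Proof of the main result}

Let $\gamma_\delta$ be the centered Gaussian density with covariance
$\delta^2I$, in the dimension given by the context. We first pass from segments
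to whole lines.

\begin{lemma}\label{lines}
Let $n\gr2$, $0<\delta\ls1$, and let $u\gr0$ belong to $L^1\cap L^n(\R^n)$. Then
$Z(F)=\|\pi_F(u*\gamma_\delta)\|_\infty$, $F\in G_{n,n-1}$, satisfies
$$(\E Z^n)^{1/n}\ls Cn^C\log^2(2/\delta)\,(\|u\|_n+\delta\|u\|_1).$$
\end{lemma}

\begin{proof}
Assume $\|u\|_1=1$, so that $Z\ls\delta^{1-n}$. Put $\delta'=(1+1/n)\delta$ and
$\eta=\delta/\sqrt n$. For $|z|\ls\eta$,
$$\frac{\gamma_\delta(x)}{\gamma_{\delta'}(x-z)}\ls
e\cdot\exp\frac{|z|^2}{2(\delta'^2-\delta^2)}\ls4.$$
So $\tilde u=u*\gamma_\delta$ and $g=4u*\gamma_{\delta'}$ satisfy
$\tilde u(x)\ls g(x')$ for $|x-x'|\ls\eta$. Let $\mathcal M$ be the maximal
function of Proposition \ref{kakeya} for $\tilde u$ and a length $R\gr2$. Let
$Y(F)$ be the supremum, over lines $l\perp F$, of
$$\iint_{x,y\in l,\ |x-y|>R/2}\tilde u(x)\tilde u(y).$$
For such a line $(\int_l\tilde u)^2\ls\mathcal M\int_l\tilde u+Y$. Hence
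$Z\ls\mathcal M+\sqrt Y$.

To estimate $Y$, compare $\tilde u$ on $l$ with $g$ on the parallel lines within
distance $\eta$. Polar coordinates in $y-x$ then give
\begin{align*}
\E Y&\ls\frac{(2/R)^{n-1}}{\omega_{n-1}\eta^{n-1}}\,
\E\int_F\iint_{x,y\in z+F^\perp}g(x)g(y)|x-y|^{n-1}\,dx\,dy\,dz\\
&=\frac{(2/R)^{n-1}}{\omega_{n-1}\eta^{n-1}}\cdot\frac{2\|g\|_1^2}{|S^{n-1}|}
\ls\Big(\frac{Cn^C}{\delta R}\Big)^{n-1}.
\end{align*}
Choose $R=Cn^C\delta^{-n-1}$ so that $\E Y\ls\delta^{n(n-1)}/4$. For
$\lambda\ls\delta^{1-n}$, Markov's inequality gives
$\nu_{n,n-1}\{Y>\lambda^2/4\}\ls\delta^{n(n-1)}\lambda^{-2}\ls(\delta/\lambda)^n$.
Together with Proposition \ref{kakeya} this shows that
$$\nu_{n,n-1}\{Z>\lambda\}\ls(A/\lambda)^n\quad(\lambda>0),\qquad
A=Cn^C\log(2/\delta)\|u\|_n+\delta.$$
Since $Z\ls\delta^{-n}A$, integration in $\lambda$ yields
$\E Z^n\ls A^n(1+n^2\log(1/\delta))$.
\end{proof}

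One more projection removes both the smoothing and the logarithm, as in
\cite{Bo}.

\begin{proposition}\label{codim2}
Let $k\gr1$, $N=k+2$, and let $g$ be a probability density in $L^{N+1}(\R^N)$.
Then
$$\Big(\int_{G_{N,k}}\|\pi_Fg\|_\infty^{k+1}\,d\nu_{N,k}(F)\Big)^{\frac1{k+1}}\ls
Ck^C\Big(\int g^{N+1}\Big)^{k/N^2}.$$
\end{proposition}

\begin{proof}
By dilation assume $\int g^{N+1}=1$. Then $\|g\|_p\ls1$ for $1\ls p\ls N+1$. Let
$\delta_j=2^{-j}$, $g_0=g*\gamma_1$, and
$g_j=g*(\gamma_{\delta_j}-\gamma_{\sqrt7\delta_j})$ for $j\gr1$. The sums
$\sum_{j\ls i}g_j*\gamma_{\delta_j}=g*\gamma_{\sqrt2\delta_i}$ converge to $g$ in
$L^1$. For $H\in G_{N,N-1}$ put $u_j=|\pi_Hg_j|$. Then for $F\subset H$,
\begin{equation}\label{LP}
\|\pi_Fg\|_\infty\ls\sum_{j\gr0}\|\pi_F(u_j*\gamma_{\delta_j})\|_\infty,
\end{equation}
where the convolutions and marginals on the right are taken in $H$.

We have $\|u_j\|_1\ls2$, and \eqref{DC} gives
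$\E\int u_j^{N+1}\ls(C\sqrt N)^{N+1}$. For $j\gr1$ we have
$|\hat g_j(\xi)|\ls\min\{1,C\delta_j^2|\xi|^2\}|\hat g(\xi)|$, where
$\hat g(\xi)=\int ge^{-2\pi i\langle x,\xi\rangle}dx$. The Fourier transform of
$\pi_Hg_j$ is the restriction of $\hat g_j$ to $H$, so
$$\E\int u_j^2=\frac{|S^{N-2}|}{|S^{N-1}|}\int\frac{|\hat g_j(\xi)|^2}{|\xi|}\,d\xi
\ls C\sqrt N\,\delta_j.$$
By H\"older's inequality,
$\E\int u_j^{N-1}\ls(\E\int u_j^2)^{\frac2{N-1}}(\E\int u_j^{N+1})^{\frac{N-3}{N-1}}$.
Therefore
$$\big(\E\|u_j\|_{N-1}^{N-1}\big)^{\frac1{N-1}}\ls CN^C\,2^{-2j/(N-1)^2}.$$
This also holds for $j=0$, because $u_0^{N-1}\ls u_0+u_0^{N+1}$. A random
hyperplane $F$ of a random $H$ has distribution $\nu_{N,k}$. Apply Lemma
\ref{lines} in $H$ to each term of \eqref{LP}, and use Minkowski's inequality.
The left-hand side of the proposition is then at most
$$CN^C\sum_{j\gr0}(j+1)^2\big(2^{-2j/(N-1)^2}+2^{-j}\big)\ls C'N^{C+6}.\qedhere$$
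\end{proof}

\begin{proof}[Proof of Theorem \ref{typical}]
By dilation assume $\|f\|_\infty=1$. Let $N=k+2$, and for $H\in G_{n,N}$ put
$Q(H)=(\int(\pi_Hf)^{n+1})^{1/n}$. H\"older's inequality for the probability
measure $\pi_Hf\,dx$ gives $(\int(\pi_Hf)^{N+1})^{1/N}\ls Q(H)$. Apply
Proposition \ref{codim2} to $\pi_Hf$ and average over $H$. Since
$k(k+1)/N\ls n$, \eqref{DC2} gives
$$\big(\E\|\pi_Ff\|_\infty^{k+1}\big)^{\frac1{k+1}}\ls Ck^C(\E Q^n)^{\frac k{nN}}
\ls Ck^C\big(C\sqrt N\,B_{n,N}\big)^{k/N}.$$
As $B_{n,N}^{k/N}\ls B_{n,k}$, this proves \eqref{moment}. The right-hand side of
\eqref{moment} is at most $C^k$, so Markov's inequality gives \eqref{tail} when
$k\gr n/4$.

Let $k<n/4$ and $R\gr1$. In orthonormal coordinates on $F$, let $K$ be the
product of $k$ de la Vall\'ee Poussin kernels. Thus $0\ls\hat K\ls1$,
$\hat K=1$ on $[-R,R]^k$, $\|K\|_1\ls3^k$ and $\|K\|_\infty\ls(3R)^k$. Estimate
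$K*\pi_Ff$ by H\"older's inequality and $\pi_Ff-K*\pi_Ff$ by Fourier inversion:
$$\|\pi_Ff\|_\infty\ls3^kR^{k/n}\|\pi_Ff\|_{n+1}+W(F),\qquad
W(F)=\int_{F\cap\{|\xi|>R\}}|\hat f|.$$
By polar coordinates, Cauchy--Schwarz and $\|f\|_2\ls1$,
$$\E W=\frac{|S^{k-1}|}{|S^{n-1}|}\int_{|\xi|>R}|\hat f(\xi)||\xi|^{k-n}d\xi
\ls\frac{|S^{k-1}|}{|S^{n-1}|^{1/2}}R^{k-n/2}\ls(Cn/R)^{n/4}.$$
Take $R=C'nt^{2k}$ with $C'$ large. Then $W\ls1$ outside a set of measure
$\frac12t^{-kn/2}$, and $R^{k/n}\ls(C\sqrt t)^k$. By \eqref{DC2},
$\|\pi_Ff\|_{n+1}\ls(C\sqrt t)^k$ outside a set of the same measure. Off these
two sets $\|\pi_Ff\|_\infty\ls(Ct)^k$, which gives \eqref{tail}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $X$ have density $f$ and let $Y=P_EX+\varepsilon P_{E^\perp}X$. The density
$f_Y$ of $Y$ satisfies $\|f_Y\|_\infty=\varepsilon^{k-n}\|f\|_\infty$. Following
\cite{PV}, compare \eqref{szarek} with \eqref{tail}, taking for $t$ a large
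absolute constant. We obtain $F'$ with $d(E,F')<1/2$ and
$$\|\pi_{F'}f_Y\|_\infty^{1/k}\ls C\varepsilon^{-(1-k/n)}\|f\|_\infty^{1/n}.$$
The subspace $F'$ is the graph of a linear map $V:E\to E^\perp$ with
$\|V\|_{\rm op}\ls1/\sqrt3$. Let $F$ be the graph of $\varepsilon V$. Then
$d(E,F)\ls\sqrt2\,\varepsilon\|V\|_{\rm op}<\varepsilon$. Put
$$Z=P_EY+V^*P_{E^\perp}Y=P_EX+\varepsilon V^*P_{E^\perp}X.$$
Up to isometries, $P_{F'}Y$ is $(I+V^*V)^{-1/2}Z$ and $P_FX$ is
$(I+\varepsilon^2V^*V)^{-1/2}Z$. Hence
$$\|\pi_Ff\|_\infty=
\Big(\frac{\det(I+\varepsilon^2V^*V)}{\det(I+V^*V)}\Big)^{1/2}\|\pi_{F'}f_Y\|_\infty
\ls\|\pi_{F'}f_Y\|_\infty.\qedhere$$
\end{proof}

\section{On the dependence on $\varepsilon$ and the range of $k$}

\noindent{\bf \S1.} For log-concave measures the factor involving $\varepsilon$
can be dropped, by \cite{KL}. A mixture of two Gaussians already requires all
of it.

\begin{proposition}
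Let $1\ls k<n$, $0<\varepsilon\ls1$ and $E\in G_{n,k}$. There is an isotropic
measure $\mu$ with bounded density such that
$L_{\pi_F\mu}\gr\frac13L_\mu/\varepsilon^{1-k/n}$ whenever $d(E,F)<\varepsilon$.
\end{proposition}

\begin{proof}
Let $\mu$ be the average of the centered Gaussian measures with covariances
$\varepsilon^2P_E+P_{E^\perp}$ and $(2-\varepsilon^2)P_E+P_{E^\perp}$. It is
isotropic, and $L_\mu\ls(2\pi)^{-1/2}\varepsilon^{-k/n}$. If
$d(E,F)<\varepsilon$, the first Gaussian has variance at most $2\varepsilon^2$ in
every direction of $F$. So
$L_{\pi_F\mu}^k\gr\frac12(4\pi\varepsilon^2)^{-k/2}$, and the claim follows.
\end{proof}

\noindent{\bf \S2.} Besicovitch sets are an obstruction in codimension one, as
was observed in \cite{DPP}. Isotropy does not remove it.

\begin{proposition}
For every $n\gr2$ there is an isotropic measure $\mu$ on $\R^n$ with
$L_\mu<\infty$ and $L_{\pi_F\mu}=\infty$ for all $F\in G_{n,n-1}$.
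\end{proposition}

\begin{proof}
Let $K$ be a compact null set containing a unit segment in every direction.
Choose open sets $U_j\supset jK$ with $\int_{U_j}(1+|x|^2)\,dx\ls2^{-j}$. Their
union has finite volume and finite second moment. So it has an affine image $U$
whose uniform probability measure $\mu$ is isotropic. The set $U$ is open and
contains arbitrarily long segments in every direction. Hence, for each
hyperplane $F$ and each $j$, the function $x\mapsto|U\cap(x+F^\perp)|$ exceeds
$j$ on a non-empty open subset of $F$.
\end{proof}

\end{document}
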